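\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\L}{\Lambda}
\renewcommand{\d}{{\rm d}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\keywords{Cox processes, continuum percolation, criticality, random environment, martingales}

\begin{document}
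\title{No percolation at criticality for Cox point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gilbert graph of a Cox point process in dimension $d\ge3$. The random intensity measure is an isotropic finite-range functional of a Poisson point process and dominates a multiple of Lebesgue measure. First, we show that there is no infinite cluster at the critical intensity and that the percolation probability is continuous. Second, we show that percolation in the full space implies percolation in a slab. The intensity measure may be unbounded, may have a singular part and need not be positively associated.
\end{abstract}

\maketitle

\section{Introduction}
For decades, the best-known open question on Bernoulli percolation was whether an infinite cluster exists at the critical point. Kozma and Nitzan~\cite{KN} reduced it to the gluing inequality
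\begin{equation}\label{knEq}
\P(o\lr A,\ o\lr t)\ge \P(o\lr A)\min_{a\in A}\P(a\lr t)
\end{equation}
on finite graphs, which was proved in 2026~\cite{Leder,OpenAI}; see~\cite{BR,Gouere,Jorritsma} for expositions. The inequality extends to independent hyperedges~\cite{OpenAI} and to the random-cluster model with $q\ge1$~\cite{JLS}, and critical long-range models are treated in~\cite{Pei}. All of these models are positively associated.

Percolation in a random environment is less well understood. Hirsch, Jahnel and Cali~\cite{HJC} began the systematic study of continuum percolation for Cox point processes and gave conditions for a non-trivial phase transition. Later work covers random radii and uniqueness~\cite{JTC}, sub-critical sharpness for bounded finite-range environments~\cite{HJM}, and Poisson lines~\cite{HJ}. For the related model of Voronoi percolation, the strictly super-critical phase is described in~\cite{DS}. A criterion for absence of critical percolation in planar models with the FKG inequality is given in~\cite{Baldasso}. None of these results says what happens to a Cox process at its critical intensity when $d\ge3$.

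The obstacle is that the argument of~\cite{KN} needs correlation inequalities and spatial symmetry for the same measure. Given the environment, the points are independent, but symmetry is lost, and the minimum in~\eqref{knEq} is governed by the worst location. After averaging over the environment, symmetry is restored, but \eqref{knEq} is not available and even the FKG inequality can fail. In this paper, we answer the question for a class of finite-range environments by an argument that does not use~\eqref{knEq}.

\medskip
The question also has a meaning in the device-to-device networks that motivated~\cite{HJC}. There, the percolation probability is the fraction of users who can communicate over arbitrary distances. Our result says that this fraction grows continuously from zero as the user density passes the threshold, however the users cluster locally.

\medskip
The main results are of two kinds. First, the set of parameters at which percolation occurs is open. Hence there is no percolation at criticality, and the percolation probability is continuous. Second, whenever percolation occurs, it occurs in a slab. This is the analogue of the theorem of Grimmett and Marstrand~\cite{GM}, which Tanemura~\cite{Tanemura} extended to the Poisson--Boolean model. The new content lies in the random environment; we make no claim of novelty for the homogeneous Poisson case.

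The method has limits. It needs $d\ge3$, isotropy, a finite range of dependence and a positive background density of points. In particular, Poisson--Voronoi and Poisson--Delaunay street systems are covered only after large cells are truncated and a background is added.

\section{Model definition and main results}
Let $\L$ be a stationary random measure on $\R^d$ with $\E[\L([0,1]^d)]=1$. Given $\L$, let $X^\la$ be a Poisson point process with intensity measure $\la\L$. The Gilbert graph $g_r(X^\la)$ joins two points if their distance is less than $r$. Its connected components are called \emph{clusters}, and it \emph{percolates} if one of them is infinite. We write $B_s(x)$ for the open ball with radius $s$ and $Q_s(x)$ for the cube with side length $s$ centered at $x$, and we put $Q_s=Q_s(o)$. As in~\cite{HJC}, the percolation probability and the critical intensity are
$$\theta(\la,r)=\la^{-1}\,\E\big[\#\{X_i\in X^\la\cap Q_1:\ X_i\text{ lies in an infinite cluster}\}\big]$$
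and $\la_c(r)=\inf\{\la:\theta(\la,r)>0\}$.

\begin{definition}\label{admDef}
The random measure $\L$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item $\L=\L(\eta)$ is a measurable function of a homogeneous, independently marked Poisson point process $\eta$ of finite intensity. There is $b>0$ such that, for every Borel set $B$, the restriction of $\L(\eta)$ to $B$ depends only on the points of $\eta$ within distance $b$ of $B$.
\item The law of $\L$ is invariant under translations and rotations.
\item $\L(\d x)\ge\alpha_0\,\d x$ for some $\alpha_0>0$.
\end{enumerate}
\end{definition}

Examples are given in Section~\ref{exSec}. An admissible measure is finitely dependent, so that $X^\la$ is ergodic and percolation has probability $0$ or $1$. Moreover, $\la_c(r)>0$ by~\cite[Theorem 2.4]{HJC}, and $\la_c(r)<\infty$ by condition (3).

\subsection{Continuity of the phase transition}
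Our main result is the following.

\begin{theorem}\label{critThm}
Let $d\ge3$ and let $\L$ be admissible. If $g_r(X^\la)$ percolates, then so does $g_{r'}(X^{\la'})$ for some $\la'<\la$ and $r'<r$. In particular, for every $r>0$,
$$\theta(\la_c(r),r)=0.$$
\end{theorem}

For the same reason, there is no percolation at the critical radius when $\la$ is fixed. Continuity holds at all other intensities as well.

\begin{theorem}\label{contThm}
Let $d\ge3$, $r>0$ and let $\L$ be admissible. For every $\la>0$ there is almost surely at most one infinite cluster, and $\la\mapsto\theta(\la,r)$ is continuous on $(0,\infty)$.
\end{theorem}

\subsection{The super-critical phase}
The next result involves no increase of the intensity.

\begin{theorem}\label{slabThm}
Let $d\ge3$ and let $\L$ be admissible. If $g_r(X^\la)$ percolates, then so does its restriction to $\R^2\times[-s,s]^{d-2}$ for some $s>0$.
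\end{theorem}

All three theorems follow from one finite-volume statement. By scaling, we take $r=1$ from now on; the normalization of $\L$ plays no role. We fix $\la$ and write $X=X^\la$. Partition $\R^d$ into cubes of side length $1/(4d)$, called \emph{cells}. A cell has diameter at most $1/4$, so it meets at most one cluster. Let $\vt$ be the probability that a given cell meets an infinite cluster.

\begin{proposition}\label{giantProp}
Let $d\ge3$, let $\L$ be admissible and assume that $\vt>0$. For every $\e>0$ there are arbitrarily large even integers $n$ with the following property. With probability at least $1-\e$, some cluster of $g_1(X\cap B_{10dn}(o))$ meets at least a fraction $\vt-\e$ of the cells in $Q_{3n}$.
\end{proposition}

Section~\ref{exSec} contains examples, and Section~\ref{mainSec} deduces the theorems from Proposition~\ref{giantProp}. Sections~\ref{exploreSec} and~\ref{glueSec} develop the two tools needed for the proposition, which is proved in Section~\ref{giantSec}.

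\subsection{Outline of proofs}
\subsubsection{Exploration}
We explore a cluster while tracking, for every cell $a$, the conditional probability that $a$ is connected to a target $T$ and the explored cluster is not. The increments of all these processes are dominated by those of a single bounded process, even though the environment is revealed along the way. Hence they cannot drop often. This gives a version of~\eqref{knEq} that loses a power of $\log|A|$ but needs no positive association.

The use of martingales along a cluster exploration goes back to Aizenman, Kesten and Newman~\cite{AKN}. Bounding the influence of the environment by that of the points is the central step of~\cite{HJM}, where it is done by a different method.

\subsubsection{Gluing}
At scale $n$, the loss is a power of $\log n$, which is too large for our purposes. If $\vt>0$, isotropy shows that a cell is connected to any set of positive density with positive probability. With this we show that a cluster enters only few mesoscopic boxes in which the cluster of $T$ is likely to be dense. We can then track boxes in place of cells, and the loss falls to a power of $\log\log n$.

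\subsubsection{The giant component}
With the improved inequality, we show that long clusters are dense. Then we bound the number of places where two dense clusters come close. For $d\ge3$, there are too few such places to form an interface. Two-arm bounds were played off against surface order in a similar way by Cerf~\cite{Cerf}.

\section{Examples}\label{exSec}
In each example, constants are chosen so that $\E[\L([0,1]^d)]=1$.

\begin{example}[Absolutely continuous environments]
Let $\Xi$ be a Poisson--Boolean model of balls with bounded radii. The density $\la_1\one\{x\in\Xi\}+\la_2\one\{x\notin\Xi\}$ from~\cite[Example 2.1]{HJC} is admissible for all $\la_1,\la_2>0$. So is the shot-noise density $\alpha_0+\sum_{y\in\eta}k(x-y)$ for every radial integrable kernel $k\ge0$ with compact support. It is unbounded unless $k$ vanishes.
\end{example}

\begin{example}[Street systems with a background]
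Let $\L$ be the sum of $\alpha_0\,\d x$ and a multiple of the length measure of a segment system $S$. We may take for $S$ an isotropic Poisson process of segments of bounded length. We may also take the points on the edges of the Voronoi tessellation of $\eta$ that are at distance less than $b$ from $\eta$, or the edges of the Delaunay simplices with circumradius less than $b/2$. In the last two cases, whether $x\in S$ is decided by $\eta\cap B_b(x)$, so condition (1) holds.
\end{example}

\begin{example}[Failure of the FKG inequality]
Let $\Xi$ be the union of the unit balls around those points of $\eta$ that have no other point within distance $10$. Let $\L$ have density $\alpha_0+\alpha_1\one\{x\in\Xi\}$ with $\alpha_1>0$. Two points at a distance between $3$ and $7$ cannot both lie in $\Xi$. Hence the numbers of Cox points in two small balls at distance $5$ are negatively correlated.
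\end{example}

\section{Proofs of Theorems~\ref{critThm}, \ref{contThm} and~\ref{slabThm}}\label{mainSec}
We write $A\lr A'$ \emph{in} $D$ if some cluster of $g_1(X\cap D)$ meets both $A$ and $A'$. For a cell $a$, the ball $B_s(a)$ is centered at the center of $a$. The cell is \emph{$s$-long} if $a\lr B_{s-1}(a)^c$ in $B_s(a)$. The probability $\vt(s)$ of this event decreases to $\vt$ as $s\uparrow\infty$.

\begin{proof}[Proof of Theorems~\ref{critThm} and~\ref{slabThm}]
Assume that $\vt>0$. Let $\e>0$ be small, and choose $s_0$ with $\vt(s_0)\le\vt+\e$. A site $z\in\Z^d$ is \emph{$n$-good} if
\begin{enumerate}
\item in each cube $Q_n(nz')$ with $|z'-z|_\infty\le1$, at most a fraction $\vt+2\e$ of the cells is $s_0$-long, and
\item some cluster of $g_1(X\cap B_{10dn}(nz))$ meets at least a fraction $\vt-\e$ of the cells in $Q_{3n}(nz)$.
\end{enumerate}
By the ergodic theorem and Proposition~\ref{giantProp}, there are arbitrarily large $n$ for which a site is good with probability at least $1-2\e$.

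For large $n$, every cell met by the cluster in (2) is $s_0$-long. This cluster therefore meets at least a fraction $\vt-3^{d+1}\e$ of the cells in each of the $3^d$ cubes in (1). For small $\e$, the clusters of two neighboring good sites thus meet a common cell. The process of good sites has a range of dependence that is bounded uniformly in large $n$. By~\cite[Theorem 0.0]{LSS}, such a process percolates in $\Z^2\times\{0\}^{d-2}$ once its marginals are sufficiently close to $1$. This proves Theorem~\ref{slabThm}.

Now keep $n$ fixed and obtain $X^{\la'}$ from $X$ by thinning. As $\la'\uparrow\la$ and $r'\uparrow1$, the graphs $g_{r'}(X^{\la'})$ and $g_1(X)$ agree in any bounded window with probability tending to $1$. Hence, for $(\la',r')$ close to $(\la,1)$, a site is good for $g_{r'}(X^{\la'})$ with probability at least $1-3\e$. The same argument shows that this graph percolates.
\end{proof}

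\begin{proof}[Proof of Theorem~\ref{contThm}]
Suppose that a ball of some fixed radius meets two infinite clusters with positive probability. By the ergodic theorem, with high probability every infinite cluster then misses a fixed positive fraction of those cells in $Q_{3n}$ that meet an infinite cluster. So it meets at most a fraction $\vt-c$ of all cells, where $c>0$ does not depend on $n$. A finite cluster with large diameter meets only cells that are $s_0$-long but do not meet an infinite cluster, and their density is small for large $s_0$. This contradicts Proposition~\ref{giantProp} and proves uniqueness.

For continuity we follow~\cite{BK}. Couple the processes $X^\la$ increasingly by independent uniform marks. A finite cluster of $X^\la$ is unchanged by a sufficiently small increase of $\la$. If $X^\la$ percolates, then so does $X^{\la'}$ for some $\la'<\la$, by Theorem~\ref{critThm}. By uniqueness, every point in the infinite cluster of $X^\la$ is joined to the infinite cluster of $X^{\la'}$ by a finite path. This path survives a sufficiently small decrease of $\la$. Hence the number of points of $Q_1$ in infinite clusters is almost surely continuous at each fixed $\la$, and dominated convergence applies.
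\end{proof}

\section{Exploration of a cluster}\label{exploreSec}
From now on, $c$ and $C$ denote positive constants that depend only on $d$, $\la$ and the model, and may change from line to line. We use the Mecke formula and the Harris inequality for Poisson processes~\cite{LP}, and the martingale representation~\cite{LPrep}. We also use Bernstein's inequality~\cite[Lemma 2.1]{vdG}: a martingale $N$ with $N_0=0$ and jumps bounded by $\e$ satisfies
\begin{equation}\label{bernEq}
\P\big(|N_t|\ge x\text{ and }\langle N\rangle_t\le v\text{ for some }t\big)\le2\exp\Big(-\frac{x^2}{2(v+\e x)}\Big).
\end{equation}

\subsection{Explorations and systems}
Put $\alpha=\la\alpha_0$ and write $X=Y+Y'$. Here $Y$ is a homogeneous Poisson point process with intensity $\alpha$, independent of $(\eta,Y')$, and $Y'$ is a Cox process with intensity measure $\la\L-\alpha\,\d x$. Put $R=b+10$.

An \emph{exploration} starts from a cell, the \emph{root}, by revealing $X$ in the root and $\eta$ within distance $R$ of it. Revealed points of $X$ are called \emph{found}. In each step, we select a found point $x$ that has not been selected before and \emph{process} it. This means that we reveal $\eta$ in $B_R(x)$ and $X$ in $B_1(x)$. The selection, and the decision to stop, use only revealed information, and only points in a bounded set are processed.

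Let $\Sigma_k$ be the region where $X$ is revealed after $k$ steps. Then $\eta$ is revealed within distance $R-1$ of $\Sigma_k$. Consequently, given the revealed information, $\eta$ is still a Poisson process where it has not been revealed, and outside $\Sigma_k$ the processes $Y$ and $Y'$ are still generated as above. A set in which $\eta$ has not been revealed is called \emph{fresh}.

We run each step in continuous time, in two phases of unit length. All points carry independent uniform time marks. In the first phase, the new points of $\eta$ and $Y$ appear at their time marks. In the second phase, the new points of $Y'$ do so. The resulting filtration is denoted by $(\F_t)$.

The exploration is \emph{greedy} for a set $Q$ if, once it has processed a point of $Q$, it continues with points of $Q$ until no unprocessed found point is left there. Such a stretch is a \emph{$Q$-round}. One can be greedy for a whole family of sets, provided that any two of them are disjoint or nested. What is revealed by the end of a $Q$-round does not depend on the order within the round.

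\begin{definition}\label{sysDef}
A \emph{system} consists of an exploration, stopping times $\sigma\le\tau$, a bounded open set $D$ and a random union $T$ of cells, the \emph{target}, with the following properties.
\begin{enumerate}
\item From time $\sigma$ on, the exploration is greedy for some set $Q\supset D$. The times $\sigma$ and $\tau$ fall between $Q$-rounds, and the decisions taken between these rounds do not depend on the order within them.
\item At time $\tau$, all found points in $D$ have been processed.
\item Given $\F_\sigma$, the target is independent of everything else. It is never revealed.
\end{enumerate}
\end{definition}

When we work with a system, we shift time so that $\sigma=0$. We also add to $\F_0$ the restriction of $\eta$ to the complement of $D^\circ=\{y:B_{2R}(y)\subset D\}$. For $t$ in step $k$ and a cell $a\subset D$, put
$$\C_t=\{\Sigma_k\lr T\text{ in }D\},\qquad G_t(a)=\P(a\lr T\text{ in }D,\ \C_t^c\mid\F_t),\qquad q=\P(\C_\tau\mid\F_0).$$
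The events $\C_t$ increase. By (2), $\C_\tau$ is the event that $T\cap D$ contains a found point at time $\tau$; we then say that $T$ is \emph{hit}. Note that
\begin{equation}\label{zeroEq}
G_t(a)=0\quad\text{as soon as $a$ contains a found point.}
\end{equation}
In a \emph{complete system}, the root lies in $D$, only points of $D$ are processed, $\sigma=0$, and we go on until no such point is left. Then $\C_t$ is the fixed event that the root is connected to $T$ in $D$, and $G_t(a)$ is a martingale.

\subsection{The number of drops}
A \emph{test} is an average of the processes $G_t(a)$ over a set of cells. Given $\mathcal N$ tests and $p\in(0,1]$, put $\sigma_0=0$. Let $\sigma_{i+1}$ be the first time at which some test is at least $p$ below its supremum since $\sigma_i$. Let $\Delta_p$ be the number of $i\ge1$ with $\sigma_i\le\tau$. It bounds the size of any family of non-overlapping time intervals in each of which some test drops by $p$.

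\begin{lemma}\label{dropLem}
Let $\ell\ge C$ and $\mathcal N/p\le e^{\ell/10}$. In every system,
\begin{enumerate}
\item $\P(\Delta_p\ge1\mid\F_0)\le C\ell q/p+e^{-\ell/2}$, and
\item $\P(\Delta_p\ge j\lceil C\ell^2/p^2\rceil\mid\F_0)\le2^{-j}$ for all $j\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
All probabilities are conditional on $\F_0$, and all processes are stopped at $\tau$. Let $\nu$ be the compensator of the point process of revealed points. For a point $\zeta$ that could be revealed at time $t$, let $I_t(\zeta)$ and $I_t^a(\zeta)$ be the jumps that this would cause in $\P(\C_t\mid\F_t)$ and in $G_t(a)$. Within a step, $G_t(a)$ is a martingale, namely the compensated sum of the jumps $I^a$. Between steps it decreases by at most the conditional probability of the part that is added to $\C_t$. The sum $A_t$ of these conditional probabilities satisfies $\E A_\tau\le q$.

For any $v\in\R^d$, we also write $I_t(v)$ for the conditional probability that $\C_t$ fails but holds after inserting $v$ into $X$. This agrees with the previous definition when $v$ can be revealed at time $t$.

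\emph{Step 1: a common bound on the jumps.} Consider step $k$, in which $x$ is processed. Inserting a point $v\in\Sigma_k$ into $X$ either makes $\C_t$ occur or leaves the set of points connected to $T$ unchanged. Hence $|I_t^a(v)|\le I_t(v)$.

Next, let $V\subset D^\circ$ be the part of $B_R(x)$ that is fresh at the start of the step. Let $\zeta$ be a marked point of $\eta$ located at $y\in V$. We couple the Cox processes with and without $\zeta$ so that they agree outside $B_b(y)$. Let $E_y$ be the event that $B_{b+1}(y)$ meets $T$ or contains a point that is connected to $T$ in $D\setminus B_b(y)$. This event is the same for both processes. Outside it, the set of points connected to $T$ is also the same. Put $s_t(y)=\P(E_y\cap\C_t^c\mid\F_t)$. With $\zeta$ inserted, this probability becomes $s_t(y)-I_t(\zeta)$. Therefore $|I_t^a(\zeta)|\le s_t(y)+|I_t(\zeta)|$.

Thus every jump of every test is bounded by $S_t(\zeta)$, where $S_t=I_t$ for points of $X$, and $S_t(\zeta)=s_t(y)+|I_t(\zeta)|$ for points of $\eta$.

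\emph{Step 2: the environment is dominated by the points.} For $y\in V$, put
$$u_y=x+(y-x)/R\qquad\text{and}\qquad B^y=B_{|y-x|-1}(y).$$
We have $|y-x|<R$, and $y$ is at distance at least $R-1$ from $\Sigma_{k-1}$, which contains $x$. Hence $u_y\in\Sigma_k\setminus\Sigma_{k-1}$. The ball $B^y\subset D$ is disjoint from $\Sigma_k$, has radius at least $b+8$, and lies within distance $1/R$ of $u_y$. We claim that
\begin{equation}\label{fillEq}
s_t(y)\le C\Big(I_t(u_y)+\int_{B^y}I_t(v)\,\d v\Big).
\end{equation}
Go through the cells contained in $B^y$ one at a time, and insert a uniform point into each cell that has no point of $Y$. Finally, insert $u_y$. On $E_y\cap\C_t^c$, the event $\C_t$ holds at the end, so one of the insertions makes it occur. The number of cells is bounded, and $Y$ is unrevealed in $B^y$. So the configuration before each insertion has a bounded density with respect to the original conditional law. This proves~\eqref{fillEq}.

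Put $\e=p/(16\ell)$ and $\psi(s)=s\min\{1,s/\e\}$, and define
$$\Psi_t=\int_0^t\psi(|I|)\,\d\nu+\int_0^t\int_V\int_{B^y}\psi(I_u(v))\,\d v\,\d y\,\d u.$$
The second time integral runs over first phases only, with $V$ belonging to the current step. The function $\psi$ is within a factor $2$ of a convex function, and $\psi(2s)\le4\psi(s)$. Moreover, $y\mapsto u_y$ is a homothety into the region where $Y$ is being revealed at rate $\alpha$. Hence \eqref{fillEq} gives
\begin{equation}\label{domEq}
\int_0^t\psi(S)\,\d\nu\le C\Psi_t.
\end{equation}

\emph{Step 3: a bound on $\Psi$.} Fix $m\ge1$, and let $\varsigma\le\tau$ be the time at which $\Psi$ reaches $c_1mp$, or $\tau$ if it does not. Here $c_1$ is a small constant. We claim that
\begin{equation}\label{psiEq}
\E\Psi_\varsigma\le C\sqrt m\,(\ell q+e^{-\ell}).
\end{equation}
Give every point $v$ of $Y$ a further independent mark $(y,u)$, uniform in $B_R(v)\times[0,1]$, which the exploration ignores. Say that $v$ is \emph{inspected} at time $u$ of the first phase of a step if $y\in V$ and $v\in B^y$. The sets $V$ of different steps are disjoint, and $B^y$ is unrevealed. Thus, in the filtration that also records the inspected points, these have compensator $\alpha|B_R(o)|^{-1}\d v\,\d y\,\d u$.

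Put $f={\rm sgn}(I)\min\{1,|I|/\e\}$ up to time $\varsigma$ and $f=0$ afterwards. Then $fI=\psi(|I|)$ and $f^2\le\psi(|I|)/\e$ up to time $\varsigma$. Let $N$ be the compensated sum of $f$ over the revealed points plus that over the inspected points. Each of the two parts is a martingale in its own filtration, with jumps at most $1$ and predictable variation at most $Cm\ell$. By~\eqref{bernEq}, $N^*=\sup_t|N_t|$ satisfies
$$\P(N^*>x)\le4\exp\big(-cx^2/(m\ell+x)\big).$$
Let $N^{(k)}$ be the increment of $N$ in step $k$, and let $\C^{(k)}$ be the event $\C_t$ during that step. Since $f$ is $(\F_t)$-predictable, the Mecke formula shows that $\E[\one_{\C^{(k)}}N^{(k)}]$ is the expected integral of $fI$ against the two compensators over step $k$. The events $\C^{(k)}$ increase, so summing over $k$ gives
$$c\,\E\Psi_\varsigma\le\E\sum_k\one_{\C^{(k)}}N^{(k)}\le2\,\E[N^*;\C_\tau]\le2xq+2\,\E[N^*;N^*>x].$$
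The choice $x=C\sqrt m\,\ell$ proves~\eqref{psiEq}.

\emph{Step 4: conclusion.} Let $U_t$ be the sum of $\int_0^t\psi(S)\,\d\nu$, of $A_t$, and of the values $S>\e$ at the points revealed up to time $t$. The expectation of the last sum up to a stopping time is at most that of the first term. By~\eqref{domEq}, \eqref{psiEq} and Markov's inequality,
$$\P(U_\tau\ge mp/4)\le\P(\Psi_\varsigma=c_1mp)+\P(U_\varsigma\ge mp/4)\le\frac{C(\ell q+e^{-\ell})}{p\sqrt m}.$$
Fix a test and an index $i$, and consider the times after $\sigma_i$ at which $U$ has increased by less than $p/4$ since $\sigma_i$. The jumps with $S>\e$, their compensator and $A$ together move the test by less than $p/4$. The remaining martingale has jumps at most $\e$ and predictable variation at most $\e p/4$. By~\eqref{bernEq}, it stays within $p/4$ of its value at $\sigma_i$, except with probability $2e^{-\ell}$. In that case the test does not drop by $p$. Hence
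$$\P(\Delta_p\ge m)\le\frac{C(\ell q+e^{-\ell})}{p\sqrt m}+2m\mathcal Ne^{-\ell}.$$
Taking $m=1$ gives (1). For $m=\lceil C\ell^2/p^2\rceil$, the right-hand side is at most $1/2$. The same argument applies conditionally from each time $\sigma_i$ on, with $q$ replaced by $1$. This gives (2).
\end{proof}

\section{Gluing}\label{glueSec}
From now on we assume that $\vt>0$. Let $J$ be a large integer and let $n=2^j$ with $J\le j\le2J$. All statements hold for $J$ sufficiently large, and all domains have diameter at most $20dn$.

We use boxes of three sizes. A \emph{$0$-box} is a cell. A \emph{$1$-box} is a cube whose side length $\rho_1$ is a fixed multiple of five cell lengths within a factor $2$ of $n\exp(-(\log J)^4)$. A \emph{$2$-box} is a cube whose side length $\rho_2\in[n/J,n]$ is a multiple of $5\rho_1$, and which is a union of $1$-boxes from one fixed partition of $\R^d$. A partition of $\R^d$ into $k$-boxes is a \emph{grid}.

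The \emph{center} of a cell is the cell itself. The center of a $1$-box or $2$-box is the concentric cube with one fifth of its side length. For each $k\in\{1,2\}$ we fix $5^d$ shifted grids whose centers cover $\R^d$. A box is \emph{visited} when a point in its center is found. The \emph{core} of a $0$-box or $1$-box is its center. The core of a $2$-box is the union of the cores of the $1$-boxes that make up its center. We write $G_t(Q)$ for the average of $G_t(a)$ over the cells in the core of $Q$. Finally, put
$$\ell_0=J^2,\quad K_0=1,\quad e_0=e^{-J},\qquad\ell_1=(\log J)^5,\quad K_1=\exp((\log J)^3),\quad e_1=J^{-10d}.$$
The number of $k$-boxes of a grid in a domain is small enough for Lemma~\ref{dropLem} to apply with $\ell=\ell_k$, for all values of $p$ used below.

The first lemma is our substitute for~\eqref{knEq}.

\begin{lemma}[Gluing]\label{glueLem}
Let $k=0$ and $p\ge e^{-J}$, or let $k=1$ and $p\ge J^{-2}$. Consider a system and an $\F_0$-measurable family $\W$ of $k$-boxes from one grid, contained in $D^\circ$ and fresh at time $0$. Assume that the average of $\P(a\lr T\text{ in }D\mid\F_0)$ over each of their cores is at least $p$. Then
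$$\P(\text{at least $K_k$ boxes of $\W$ are visited by time $\tau$}\mid\F_0)\le C\ell_kq/p+e_k.$$
\end{lemma}

A path of diameter at least $n/J^2$ visits at least $K_1$ boxes in one of the $5^d$ grids of $1$-boxes. So Lemma~\ref{glueLem} with $k=1$ also bounds the probability that such a path is found in a region where all cells have connection probability at least $p$. The next lemma is the only place where isotropy enters.

\begin{lemma}[Spreading]\label{spreadLem}
Let $k$ and $p$ be as in Lemma~\ref{glueLem}. Let $\beta\ge J^{-4}$, and let $s\ge\sqrt n$ if $k=0$ and $s\ge n/J^2$ if $k=1$. Let $a$ be a cell, and let $\W$ be a family of $k$-boxes in $B_s(a)$, from one grid, whose cores have total volume at least $\beta s^d$.
\begin{enumerate}
\item With probability at least $c\beta$, the cluster of $a$ in $B_{2s}(a)$ visits at least $K_k$ boxes of $\W$.
\item Let $D\supset B_{2s}(a)$, and let $T$ be a target independent of $(\eta,X)$. Assume that the average of $\P(\,\cdot\lr T\text{ in }D)$ over each core of $\W$ is at least $2p$. Then $\P(a\lr T\text{ in }D^+)\ge c\beta p/\ell_k$, where $D^+$ is the $3R$-neighborhood of $D$.
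\end{enumerate}
\end{lemma}

For the third lemma, let $k\in\{1,2\}$. Consider a system and the boxes of a grid of $k$-boxes that lie in $D^\circ$ and are fresh at time $0$. Assume that the exploration is greedy for these boxes and, if $k=2$, also for the $1$-boxes that make them up. Such a box $Q$ is \emph{$p$-exposed} if it is visited by time $\tau$, and $G_t(Q)\ge p$ at the start of every $Q$-round up to and including the one of the first visit. Let $N_k(p)$ be the number of $p$-exposed boxes.

\begin{lemma}[Counting]\label{countLem}
Conditionally on $\F_0$, the following bounds hold.
\begin{enumerate}
\item If $p\ge J^{-3}$, then $\E N_1(p)\le\exp(C(\log J)^2)$.
\item If $A>0$ is fixed and $p\ge(\log J)^{-A}$, then $\E N_2(p)\le\exp(C_A(\log\log J)^2)$.
\end{enumerate}
\end{lemma}

The three lemmas are proved together. We first obtain Lemmas~\ref{glueLem} and~\ref{spreadLem} for $k=0$, then Lemma~\ref{countLem}(1), then Lemmas~\ref{glueLem} and~\ref{spreadLem} for $k=1$, and finally Lemma~\ref{countLem}(2).

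\begin{proof}[Proof of Lemma~\ref{glueLem}]
We may assume that $q\le p/4$, so that $G_0(Q)\ge3p/4$ for all $Q\in\W$. If $k=1$, we reorder the steps within the rounds in Definition~\ref{sysDef}(1) so that the exploration is greedy for the boxes of the grid in $D^\circ$. This changes neither $q$ nor the event in question.

Apply Lemma~\ref{dropLem}(1) to the tests $G_t(Q)$, $Q\in\W$. Except with probability $C\ell_kq/p+e^{-\ell_k/2}$, all of them stay above $p/2$. If $k=0$, then no box of $\W$ is visited, by~\eqref{zeroEq}. If $k=1$, then every visited box of $\W$ is $p/2$-exposed. By Lemma~\ref{countLem}(1), we have $\P(N_1(p/2)\ge K_1\mid\F_0)\le e_1/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{spreadLem}]
(1) With probability at least $c$, there is a path from the ball inscribed in $a$ to the complement of $B_s(a)$. On this event, choose such a path uniformly among the self-avoiding ones that end at their first exit. Join its points by segments. For $t\in(1,s)$, let $\gamma(t)$ be the first point of this curve at distance $t$ from the center of $a$. By isotropy, $\gamma(t)$ is uniform on the sphere.

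Let $W$ be the union of the cores of $\W$, each shrunk by a factor $2$ if $k=1$. The set $\{t:\gamma(t)\in W\}$ has length at most $s$ and expected length at least $c\beta s$. So its length is at least $c\beta s$ with probability at least $c\beta$. If $k=1$, the path then visits at least $c\beta s/\rho_1\ge K_1$ boxes of $\W$.

If $k=0$, then some cell of $\W$ lies entirely within distance $3/4$ of a point of the path. Either the path meets $W$, or it is a path in $X\setminus W$. Given $X\setminus W$, each cell of $\W$ contains a point of $Y$ with probability at least $c$. The claim follows in both cases.

(2) Put $\bar q=\P(a\lr T\text{ in }D^+)$, and consider the complete system with root $a$, domain $D^+$ and target $T$. Remove from $\W$ the boundedly many boxes that are not fresh at time $0$. Let $B=B_{R+b+1}(a)$. Given $\L$, the cells meeting $B$ are all occupied with probability at least $c$. So the Harris inequality, applied given $\L$, yields $\P(B\lr T\text{ in }D)\le C\bar q$. Since $X\cap(D\setminus B)$ is independent of $\F_0$, every cell $a'$ satisfies
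$$\P(a'\lr T\text{ in }D^+\mid\F_0)\ge\P(a'\lr T\text{ in }D\setminus B)\ge\P(a'\lr T\text{ in }D)-C\bar q.$$
If $C\bar q\ge p$, there is nothing to prove. Otherwise Lemma~\ref{glueLem} applies, and together with (1) it gives $c\beta\le C\ell_k\bar q/p+e_k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{countLem}]
Write $\rho=\rho_k$ and $\ell=\ell_{k-1}$, and put $m=\lceil\ell^4/p^2\rceil$ and $\delta=1/(40m)$. Let $M_k$ be the number of $k$-boxes under consideration. As tests we take the $(k-1)$-boxes that make them up, and we put $\Delta=\Delta_{p/12}$. By Lemma~\ref{dropLem}(2),
$$\E\Delta\le m\qquad\text{and}\qquad M_k\,\P(\Delta\ge m)\le1.$$

\emph{Step 1: attempts.} We group the rounds of each $k$-box $Q$ into \emph{attempts}. The first attempt starts with the first $Q$-round, provided that $G(Q)\ge p$ at that time. When an attempt starts, we \emph{mark} the $(k-1)$-boxes in the center of $Q$ for which $G\ge p/2$. They make up at least a fraction $p/2$ of these boxes. The attempt ends at the start of the first later $Q$-round at which some marked box has $G<p/3$, or at time $\tau$. In the former case, a new attempt starts, provided that $G(Q)\ge p$. Every attempt except possibly the last one contains a drop by $p/6$. So $Q$ has at most $m$ attempts if $\Delta<m$.

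Let $Q(\kappa)$ be the open cube concentric with $Q$ with side length $2\kappa\rho$. For a given attempt, let $\kappa$ be the largest number in $[0,2/5]$ such that $Q(\kappa)$ is fresh at its start. We retain only attempts that are among the first $m$ of their box and have $\kappa\ge1/4$. Such an attempt \emph{advances} if it finds a point in $Q(\kappa-4\delta)$. The first attempt has $\kappa=2/5$, and an attempt that does not advance decreases $\kappa$ by at most $5\delta$. Since $5\delta m=1/8$, we obtain
\begin{equation}\label{advEq}
\E N_k(p)\le1+\E[\text{number of advancing attempts}].
\end{equation}

\emph{Step 2: a local target.} Fix a retained attempt and condition on the information at its start. Keep the core of each marked box independently with probability $1/K_{k-1}$, and let $T'$ be the union of the kept cores. We claim that for every cell $a\subset Q(\kappa-2\delta)$,
\begin{equation}\label{chainEq}
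\P\big(a\lr T'\text{ in }Q(\kappa-\delta/2)\big)\ge p':=p\,(c/\ell)^{C\log m}.
\end{equation}
Since $Q(\kappa)$ is fresh, $X$ has its unconditional law in $Q(\kappa-\delta/2)$. Some ball of radius $\rho/200$ with midpoint in the center of $Q$ contains marked boxes whose cores have total volume at least $cp\rho^d$. By Lemma~\ref{spreadLem}(1), every cell in this ball is connected to $T'$ in $Q(1/5)$ with probability at least $cp$.

Next, suppose that all cells of a ball $B_s(z)$ with $B_{12s}(z)\subset Q(\kappa-\delta)$ have connection probability at least $p''$. By Lemma~\ref{spreadLem}(2), all cells of $B_{3s}(z)$ then have connection probability at least $cp''/\ell$, in a domain enlarged by $3R$. We iterate this along a segment, with radii proportional to the distance from the boundary of $Q(\kappa-\delta)$. Every cell of $Q(\kappa-2\delta)$ is reached in $C\log(1/\delta)$ steps, with radii at least $c\delta\rho$. The total enlargement of the domain $Q(\kappa-\delta)$ is less than $\delta\rho/2$. This proves~\eqref{chainEq}.

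Note that $p'\ge\exp(-C(\log J)^2)$ if $k=1$, and $p'\ge\exp(-C_A(\log\log J)^2)$ if $k=2$. So Lemmas~\ref{glueLem} and~\ref{spreadLem} are used within their ranges.

The start and the end of the attempt, the domain $Q(\kappa)$ and the target $T'$ form a system. An advancing attempt finds a path that crosses $Q(\kappa-3\delta)\setminus Q(\kappa-4\delta)$. Lemma~\ref{glueLem}, applied to each grid of $(k-1)$-boxes, gives
\begin{equation}\label{attEq}
\P(\text{the attempt advances})\le C(\ell/p')\,\P(T'\text{ is hit during the attempt})+5^de_{k-1}.
\end{equation}

\emph{Step 3: hits are rare.} Call an attempt \emph{irregular} if some test drops by $p/12$ within one of its $Q$-rounds. Different rounds do not overlap in time, so there are at most $\Delta$ irregular attempts in total. In a regular attempt, every marked box has $G\ge p/4$ throughout its $Q$-rounds.

If $k=1$, then by~\eqref{zeroEq} a regular attempt never hits $T'$. If $k=2$, every marked box that is visited in a regular retained attempt is $p/4$-exposed, because it was fresh when the attempt started. After such a visit, no further attempt of $Q$ is retained. The thinning is independent of the exploration. Hence, by part (1), the expected number of regular attempts that hit their target is at most $\E N_1(p/4)/K_1\le1$.

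In both cases, the expected number of retained attempts that hit their target is at most $m+1$. There are at most $mM_k$ retained attempts, and $mM_ke_{k-1}\le1$. Summing~\eqref{attEq} and using~\eqref{advEq}, we get $\E N_k(p)\le C\ell m/p'$. This implies both assertions.
\end{proof}

\section{Proof of Proposition~\ref{giantProp}}\label{giantSec}
We put
$$L=(\log J)^7,\qquad\Gamma=\exp((\log\log J)^3),\qquad M=\exp((\log\log J)^4),\qquad w=n/M.$$
Every fixed power of $\Gamma$ is $M^{o(1)}$, and $M=J^{o(1)}$.

Let $C_s(a)$ be the set of cells that are connected to $a$ in $B_s(a)$. We use a ghost field as in~\cite{AB}: each cell is declared \emph{green} independently with probability $h$. Put
$$\varphi_s(h)=\P(C_s(a)\text{ contains a green cell})=1-\E\big[(1-h)^{|C_s(a)|}\big].$$
For large $s$, define $h(s)$ by $\varphi_s(h(s))=\vt/2$. Then $h(s)$ is non-increasing, and $cs^{-d}\le h(s)\le1/2$.

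\subsection{Choice of the scale}
There is a constant $A$ such that, for every large $J$, some $j\in[J,2J]$ satisfies
\begin{equation}\label{scaleEq}
\vt(n2^{-\sqrt J})-\vt(n)\le AJ^{-1/2},\qquad h(s/(10L))\le(\log J)^Ah(s)\quad\text{for }s\in\{w/100,\,n/L\}.
\end{equation}
Indeed, by telescoping, the sum over $j$ of the first difference is at most $\sqrt J+1$. For each of the two choices of $s$, the sum of $\log(h(s/(10L))/h(s))$ is at most $CJ\log L$. So \eqref{scaleEq} follows from Markov's inequality. We fix such a $j$.

The events that cells are $n2^{-\sqrt J}$-long are independent at distances larger than $Cn2^{-\sqrt J}$. We apply Chebyshev's inequality to them, and Markov's inequality to the first bound in~\eqref{scaleEq}. For every $\e>0$, every $s\in[n/J,n]$ and every set of at least $c(n/J)^d$ cells, this gives
\begin{equation}\label{llnEq}
\P(\text{the fraction of $s$-long cells in the set is less than }\vt-\e)\le C_\e J^{-1/2}.
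\end{equation}

\subsection{Long clusters are dense}
First, we show that a long cluster is at least as large as a typical cluster on a slightly smaller scale.

\begin{lemma}\label{fatLem}
Let $s\in[n/J,n]$ and $\varphi_{s/L}(h)\ge\vt/16$. Then, with probability at least $1-1/J$, either $a$ is not $s$-long or $C_s(a)$ contains a green cell.
\end{lemma}

\begin{proof}
Put $t_i=10is/L$. Explore from $a$ in stages, where stage $i$ processes points in $B_{t_i}(a)$ until none is left. After stage $i$, the shell $D$ with radii $t_i+s/L$ and $t_{i+1}$ is fresh. Consider the system given by stage $i+1$, this shell, and the green cells contained in it.

Every cell between the radii $t_i+4s/L$ and $t_i+7s/L$ is connected to the target with conditional probability at least $\vt/16$. By Lemma~\ref{glueLem}, the stage crosses this middle part with conditional probability at most $C\ell_1q+5^de_1$. So either the crossing probability is at most $1/2$, or $q\ge c/\ell_1$. In both cases, the probability of crossing without a hit is at most $1-c/\ell_1$, given the past and the colors in the earlier shells. If $a$ is $s$-long, then at least $L/20$ shells are crossed. Finally, $(1-c/\ell_1)^{L/20}\le1/J$.
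\end{proof}

\begin{lemma}\label{denseLem}
For $s\in\{w/100,\,n/L\}$ and every cell $a_0$, we have $\P(|C_s(a_0)|\ge s^d\Gamma^{-3d})\ge\vt/8$.
\end{lemma}

\begin{proof}
Suppose not. Put $h=h(s)$ and $h'=h(s/(10L))$. Consider the complete system with root $a_0$ and domain $B_s(a_0)$, whose target consists of the green cells. Let $\C$ be the event that the root is connected to the target, and put $\pi=\P(\C^c\mid X)=(1-h)^{|C_s(a_0)|}$. Since $\P(\C)=\vt/2$, the expectation of $\pi$ on the event that $a_0$ is $s$-long is at least $\vt/2$. Hence, with probability at least $\vt/4$, the cell $a_0$ is $s$-long and $\pi\ge\vt/4$.

Call a cell $a$ \emph{rich} if $|C_{s/10}(a)|\ge1/h'$. By Lemma~\ref{fatLem}, a cell is $s/10$-long but not rich with probability at most $C/J$. Take $2$-boxes with side length within a factor $2$ of $s/\Gamma^2$. Let $\EE$ be the event that
\begin{enumerate}
\item $a_0$ is $s$-long, $\pi\ge\vt/4$ and $|C_s(a_0)|<s^d\Gamma^{-3d}$, and
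\item for every $2$-box in $B_{s/2}(a_0)$ from one of the $5^d$ grids, at least a fraction $\vt/2$ of the cells in its core is rich.
\end{enumerate}
There are at most $C\Gamma^{2d}$ such boxes. So \eqref{llnEq} and our assumption give $\P(\EE)\ge\vt/10$. On $\EE$, the cluster of $a_0$ visits at least $c\Gamma^2$ of these boxes in one of the grids. Fix a grid for which the corresponding event $\EE'\subset\EE$ has probability at least $c$, and explore greedily for it, as required in Lemma~\ref{countLem}.

Each core has at least $cs^d\Gamma^{-2d}$ cells. On $\EE'$, at least a fraction $\vt/4$ of them is therefore rich and not in $C_s(a_0)$. For such a cell $a$, the sets $C_{s/10}(a)$ and $C_s(a_0)$ are disjoint. By~\eqref{scaleEq},
$$\P(a\lr T\text{ in }B_s(a_0),\ \C^c\mid X)\ge\big(1-(1-h)^{1/h'}\big)\pi\ge c(\log J)^{-A}.$$
Consequently, $G_t(Q)\ge c(\log J)^{-A}\,\P(\EE'\mid\F_t)$ for all $t$ and all boxes $Q$ of the grid in $B_{s/2}(a_0)$.

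By optional stopping, with probability at least $\P(\EE')/2$ the event $\EE'$ occurs and $\P(\EE'\mid\F_t)$ never falls below $\P(\EE')/2$. In that case all visited boxes, apart from boundedly many near the root, are $p$-exposed with $p=(\log J)^{-A-1}$. Thus $\E N_2(p)\ge c\Gamma^2$, which contradicts Lemma~\ref{countLem}(2).
\end{proof}

We record two consequences. First, for $h_*=\Gamma^{3d}(L/n)^d$ we have $\varphi_{n/L}(h_*)\ge\vt/16$. So Lemma~\ref{fatLem} with $h=h_*$ gives
\begin{equation}\label{captureEq}
\P(a\text{ is $n$-long and $C_n(a)$ contains no green cell})\le1/J.
\end{equation}

Second, let $w'\in\{w,100w\}$, and let $a_*\subset B_{w/100}(z)$ be a cell. Then
\begin{equation}\label{twoPointEq}
\P\big(a\lr a_*\text{ in }B_{w'/2}(z)\big)\ge\Gamma^{-C}\qquad\text{for all cells }a\subset B_{w'/20}(z).
\end{equation}
Indeed, put $s=w/100$. By Lemma~\ref{denseLem}, the average of $\P(\,\cdot\lr a_*\text{ in }B_s(a_*))$ over the cells in $B_s(a_*)$ is at least $\Gamma^{-C}$. Hence, in one of the grids, the $1$-boxes whose core average is at least $\Gamma^{-C}$ have cores of total volume at least $\Gamma^{-C}w^d$. Now apply Lemma~\ref{spreadLem}(2) with radius $w'/10$ and domain $B_{w'/4}(z)$.

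\subsection{Two distinct clusters are rarely close}
From now on, $D=B_{10dn}(o)$, and connections are understood in $D$.

\begin{lemma}\label{armLem}
Let $x,y\subset D$ be cells. Let $\mathcal Z\subset Q_{3n}$ be such that the balls $B_{100w}(z)$, $z\in\mathcal Z$, are disjoint, and choose cells $a_z\subset B_{w/100}(z)$. Then
$$\sum_{z\in\mathcal Z}\P\big(x\lr B_{w/100}(z),\ a_z\lr y,\ x\not\lr y\big)\le\Gamma^CM^{4d/7}.$$
\end{lemma}

\begin{proof}
Consider the complete system with root $x$ and target $y$, explored greedily for all balls $B_{100w}(z)$ and $B_w(z)$. We discard the boundedly many $z$ for which the larger ball is not fresh at time $0$. For $w'\in\{w,100w\}$, call $B_{w'}(z)$ \emph{$p$-exposed} if a point of $B_{w'/100}(z)$ is found, and $G_t(a_z)\ge p$ at the start of every round of $B_{w'}(z)$ until then. We claim that, for $p\ge1/J$,
\begin{equation}\label{ballEq}
\sum_z\P(B_{w'}(z)\text{ is $p$-exposed})\le\Gamma^Cp^{-2}.
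\end{equation}

To see this, consider the system with domain $B_{9w'/10}(z)$ and target $a_z$. It starts with the first round of $B_{w'}(z)$. It ends at the first start of such a round at which $G_t(a_z)<p$, or at the end of the exploration. By~\eqref{twoPointEq} and Lemma~\ref{glueLem}, the ball is $p$-exposed with probability at most
$$\Gamma^C\,\P(a_z\text{ is hit in this system})+5^de_1.$$
By~\eqref{zeroEq}, a hit forces $G_t(a_z)$ to drop by $p$ within a single round. Rounds of different balls do not overlap in time. So Lemma~\ref{dropLem}(2), applied to the tests $G_t(a_z)$, bounds the expected number of hits by $C\ell_1^2p^{-2}$. Since $|\mathcal Z|\le CM^d$, this proves~\eqref{ballEq}.

Now put $p_1=M^{-3d/7}$ and $p_2=M^{-2d/7}$. Recall that $G_t(a_z)$ is the conditional probability of $\{a_z\lr y,\ x\not\lr y\}$. If $x\lr B_{w/100}(z)$, then one of the following happens.
\begin{enumerate}
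\item $G_t(a_z)<p_1$ at some time.
\item $B_{100w}(z)$ is $p_1$-exposed, and $G_t(a_z)<p_2$ at some time after the first point of $B_w(z)$ is found.
\item $B_w(z)$ is $p_2$-exposed.
\end{enumerate}
Whether $B_{100w}(z)$ is $p_1$-exposed is known when the first point of $B_w(z)$ is found. By optional stopping and~\eqref{ballEq}, the sum in the lemma is therefore at most
$$C+CM^dp_1+\Gamma^Cp_2p_1^{-2}+\Gamma^Cp_2^{-2}\le\Gamma^{C'}M^{4d/7}.\qedhere$$
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{giantProp}]
We may assume that $\e<\vt/2$. Color the cells contained in $D$ green with probability $h_*$. A cluster of $g_1(X\cap D)$ is \emph{green} if it meets a green cell. The expected number of pairs of green cells is at most $\Gamma^C$.

Let $\mathcal L$ be the set of points in $Q_{3n}$ of the cubic lattice with spacing $w/(1000d)$. Let $\EE$ be the event that, in $Q_{3n}$ and in each ball $B_{w/200}(z)$ with $z\in\mathcal L$, at least a fraction $\vt-\e/2$ of the cells meets a green cluster. By~\eqref{llnEq} and~\eqref{captureEq},
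$$\P(\EE^c)\le C_\e M^dJ^{-1/2}\longrightarrow0\qquad\text{as }J\to\infty.$$

Call $z\in\mathcal L$ \emph{split} if two distinct green clusters meet $B_{w/100}(z)$. Suppose that $z$ is split, and let $a\subset B_{w/200}(z)$ be a cell that meets a green cluster. Then there are green cells $x,y$ with $x\lr B_{w/100}(z)$, $a\lr y$ and $x\not\lr y$. On $\EE$, this applies to at least a fraction $\vt/2$ of the cells $a$. We divide $\mathcal L$ into boundedly many sets to which Lemma~\ref{armLem} applies, average over the choice of the cells $a_z$, and sum over green $x$ and $y$. This gives
$$\E[\text{number of split points};\ \EE]\le\Gamma^CM^{4d/7}.$$

Pick two cells of $Q_{3n}$ independently and uniformly. Join their nearest points of $\mathcal L$ by the lattice path that adjusts one coordinate after the other. A given lattice point lies on this path with probability at most $CM^{1-d}$. For neighbors $z,z'\in\mathcal L$ we have $B_{w/200}(z')\subset B_{w/100}(z)$. Hence, if $\EE$ occurs and the path contains no split point, then all balls $B_{w/100}(z)$ along the path meet one and the same green cluster, and no other. It follows that
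$$\P(\text{the two cells meet distinct green clusters},\ \EE)\le\Gamma^CM^{1-3d/7}.$$
The right-hand side tends to $0$ as $J\to\infty$, because $d\ge3$.

Let $f_1,f_2,\dots$ be the fractions of the cells of $Q_{3n}$ that are met by the green clusters. We have shown that $\sum_{i\ne i'}f_if_{i'}\to0$ in probability. Moreover, $\sum_if_i\ge\vt-\e/2$ on $\EE$. Since
$$\max_if_i\ge\frac{\sum_if_i^2}{\sum_if_i}=\sum_if_i-\frac{\sum_{i\ne i'}f_if_{i'}}{\sum_if_i},$$
we conclude that $\max_if_i\ge\vt-\e$ with probability tending to $1$.
\end{proof}

\end{document}
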